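\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,margin=28mm]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sfC}{\mathsf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
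\theoremstyle{definition}
\newtheorem*{assumption}{Assumption}

\begin{document}

\title[Relaxation of the Calogero--Moser gas]{The hyperbolic Calogero--Moser gas: convergence to the generalised Gibbs ensemble at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82C23; secondary 37J35, 82C22, 47B80}
\keywords{Calogero--Moser system, generalised Gibbs ensemble, approach to equilibrium}

\begin{abstract}
We prove that the infinite classical gas with $1/\sinh^2$ interaction, started from independent gaps and momenta, converges in law to a generalised Gibbs ensemble as $t\to\infty$. The density and the coupling constant are arbitrary, and no time average is taken. The limit depends only on the conserved densities and is given by an explicit formula.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The Calogero--Moser gas}
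Fix $g>0$. The hyperbolic Calogero--Moser system consists of particles on the line which obey
\begin{equation}\label{a1}
\dot x_j=p_j,\qquad \dot p_j=-\sum_{i\ne j}V'(x_j-x_i),\qquad V(x)=\frac{g^2}{4\sinh^2(x/2)}.
\end{equation}
A \emph{configuration} is a finite or infinite set $\om=\{(x_j,p_j)\}$, labelled so that $x_j<x_{j+1}$. It defines two operators in $\ell^2(\om)$: the position $X=\diag(x_j)$ and the \emph{Lax operator}
\[
L_{jj}=p_j,\qquad L_{ij}=\frac{\ii g}{2\sinh((x_i-x_j)/2)}\quad(i\neq j).
\]
For finite $\om$, the flow preserves the spectrum of $L$ \cite{CRM,OP}. We fix a large $R$ and work in the set $\Omega$ of configurations with $\norm L\le R$. There the momenta are bounded and the particles are separated by some $d>0$. The set $\Omega$ is compact for local (vague) convergence, and \eqref{a1} defines a flow on its doubly infinite elements, see Section~\ref{sec.flow}.

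The \emph{density of states} of a translation invariant law on $\Omega$ is the measure $\rho$ given by
\[
\int f\,d\rho=\E\sum_{x_j\in[0,1)}f(L)_{jj}.
\]
Its moments are the densities of the conserved quantities $\Tr L^k$, which prevent relaxation to thermal equilibrium. The \emph{generalised Gibbs ensemble hypothesis} predicts that an integrable system with sufficiently random initial data relaxes nevertheless, and that the limit is a Gibbs state for a combination of all the conserved quantities, determined by their densities. See \cite{RDYO} for quantum systems and \cite[Section~2]{Sp1}, \cite{Sp2} for classical ones. This hypothesis underlies generalised hydrodynamics. We prove it for \eqref{a1}.

\subsection{Main results}
\begin{assumption}
Under the initial law $\mu_0$, the positions form a stationary renewal process. The momenta are i.i.d.\ and independent of the positions. The gaps $x_j-x_{j-1}$ and the momenta have bounded densities $f_1$ and $f_2$, which are piecewise Lipschitz with finitely many pieces. The density $f_2$ has compact support. The density $f_1$ vanishes near $0$, has unbounded support and has a finite exponential moment.
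\end{assumption}

For example, the gaps may be shifted exponential variables and the momenta uniform on an interval. We take $R$ so large that $\mu_0(\Omega)=1$. Let $\mu_t$ be the law at time $t$, let $\rho$ be the density of states of $\mu_0$, and put
\[
\kappa(\la)=\log\Bigl(1+\frac{g^2}{\la^2}\Bigr),\qquad \gamma=1-\kappa*\rho,\qquad n=\frac\rho\gamma .
\]
The function $\kappa$ is the two-body scattering shift. We will see in Lemma~\ref{lma.loc} that $\rho$ is a bounded function and that $\inf\gamma>0$.

\begin{theorem}\label{thm.main}
Let $g>0$ and let $\mu_0$ satisfy the Assumption. As $t\to\infty$, the laws $\mu_t$ converge weakly to a probability measure $\mu_\rho$ with the following properties:
\begin{enumerate}[\rm(i)]
\item $\mu_\rho$ depends on $\mu_0$ only through $\rho$;
\item $\mu_\rho$ is invariant under translations and under the flow, and its density of states is $\rho$;
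\item $\mu_\rho$ is the thermodynamic limit of the Gibbs measures $e^{\Tr\log n(L)}\prod_j dx_j\,dp_j$ on the containers \eqref{b10}.
\end{enumerate}
\end{theorem}

Our second result, Theorem~\ref{thm.formula}, expresses $\mu_\rho$ through a Poisson process of intensity $n$. Its statement needs some preparation and is given in Section~\ref{sec.formula}.

\subsection{The ideal gas}
For $g=0$ the theorem reduces to the classical convergence of a free gas to a Poisson process, see \cite{DS}. The mechanism is shear. Changing one momentum by $\eps$ hardly affects the probability of the initial data, but moves the particle by $\eps t$ at time $t$. Thus the particle arrives at a nearly uniform place in a background which does not depend on it. For $g>0$, this particle undergoes a number of collisions of order $t$, and the difficulty is to find a perturbation which leaves the background alone.

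\subsection{Methods used in the proof}
The operators $e^X$ and $L$ satisfy a commutation relation with a rank one remainder. It gives an explicit solution of \eqref{a1} \cite{OP,Ru}, which we read as a determinantal process on the eigenvalues of $L$. We perturb a single \emph{eigenvalue}, in coordinates chosen so that the perturbation is local at time zero. This gives an upper bound on the joint law of an eigenvector and its background at time $t$. The bound passes to weak limits, and conservation of $\rho$ forces it to be an equality. The equality is then converted into Mecke's characterisation of the Poisson process \cite{Me}.

Several ingredients have precedents. Labelling eigenvalues by localisation centres, and Lemma~\ref{lma.move}(i), are analogous to Aggarwal's approach to the Toda lattice \cite{A1,A2}. The coordinates \eqref{d4} are a counterpart of the bidiagonal coordinates of \cite{LST}. Localisation is proved by fractional moments \cite{AM}, with large gaps in the role of the barriers of \cite{SS}, and $\gamma$ enters through a formula of Thouless type \cite{Th}. Particle--hole transformations with Cauchy kernels appear in \cite{BO}.

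\subsection{Relation to other results}
Convergence to a stationary state is classical for hard rods \cite{DS} and for harmonic chains \cite{BPT}, which reduce to free motion and to linear equations respectively. For \eqref{a1}, the functions $\gamma$, $n$ and the effective velocity \eqref{e1} are those of generalised hydrodynamics, as developed by Spohn \cite{Sp2}. The closest rigorous work concerns the Toda lattice. Aggarwal \cite{A1,A2} established effective velocities in thermal equilibrium, and Aggarwal and Nicoletti obtained the equilibrium fluctuations \cite{AN1} and the hydrodynamic limit \cite{AN2}. Those theorems describe conserved quantities and quasi-particles on large scales, whereas Theorem~\ref{thm.main} identifies the limit of every continuous local observable out of equilibrium. We know of no published proof of such a statement for \eqref{a1} at any positive density.

We do not treat the rational potential $1/x^2$, for which our proof of localisation fails.

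\subsection{Notation}
We write $\om-y=\{(x_j-y,p_j)\}$. The \emph{mirror image} of $\om$ is $\{(-x_j,-p_j)\}$; its Lax operator is $-L$. The mean gap is denoted by $a$. We put
\[
F(x)=\frac1{1+e^{-x}},\qquad u=F'=F(1-F),\qquad \int u=1 .
\]
For a vector $b$, the operator $\jap{\cdot,b}b$ is written $bb^*$. A principal submatrix of $Q$ is written $Q_I$. The constants $c,C>0$ depend only on $g$, $\mu_0$ and $R$. For $0\le r<g$, the function $\log\frac{\la^2+g^2}{\la^2+r^2}$ is positive definite, since its Fourier transform is $2\pi(e^{-r\abs\xi}-e^{-g\abs\xi})/\abs\xi$. In particular $\kappa$ is positive definite. Standard probabilistic facts are listed in Appendix~A.

\section{Explicit formula for the limit state}

\subsection{The flow}\label{sec.flow}
Consider two solutions with values in $\Omega$, both containing the labels $\abs{j-j_0}\le m$. Put
\[
\delta(t)=\sum_{\abs{j-j_0}\le m}e^{-d\abs{j-j_0}/2}\bigl(\abs{x_j-\tilde x_j}+\abs{p_j-\tilde p_j}\bigr).
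\]
Since $\abs{x_i-x_j}\ge d\abs{i-j}$ and $V',V''=O(e^{-\abs x})$, Gronwall's lemma gives
\begin{equation}\label{b1}
\delta(t)\le e^{C\abs t}\bigl(\delta(0)+Ce^{-dm/2}\bigr).
\end{equation}
Finite parts of $\om\in\Omega$ lie in $\Omega$ and stay there under the flow. If $\om$ is doubly infinite, then by \eqref{b1} their trajectories converge to the unique solution in $\Omega$ with data $\om$, and this solution depends continuously on $\om$.

\subsection{Finite configurations}
Let $\om$ have $N$ particles, and put $A=e^X$ and $b=(e^{x_j/2})_j$. Then
\begin{equation}\label{b2}
AL-LA+\ii gA=\ii g\,bb^* .
\end{equation}
Multiplying by $A^{-1}$ on the right and taking determinants, we get
\begin{equation}\label{b3}
\frac{\det(L-z+\ii g)}{\det(L-z)}=1+\ii g\sum_{i,j}e^{(x_j-x_i)/2}\,(L-z)^{-1}_{ij}.
\end{equation}
Let $\la_k,\psi_k$ be the eigenvalues and normalised eigenvectors of $L$, and let $w_k=\jap{A\psi_k,\psi_k}$.

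\begin{theorem}[\cite{Ru}]\label{thm.Ru}
The map $\om\mapsto\{(\la_k,\log w_k)\}$ is a bijection from the $N$-particle configurations onto the $N$-point subsets of $\R^2$ with distinct $\la_k$. It takes $\prod dx_j\,dp_j$ to $\prod d\la_k\,d\log w_k$. The flow acts by $w_k\mapsto e^{t\la_k}w_k$.
\end{theorem}

The angle variables of \cite{Ru} differ from $\log w_k$ by functions of the eigenvalues, which does not affect this statement. By \eqref{b2}, in the basis $\psi_k$ with suitable phases, $A$ is the Cauchy matrix $\ii g\sqrt{w_kw_l}/(\la_l-\la_k+\ii g)$. Expansion in principal minors gives
\begin{equation}\label{b4}
\begin{gathered}
\tau(y):=\prod_j(1+e^{x_j-y})=\sum_{S\subset\{1,\dots,N\}}W_y(S),\\
\log W_y(S)=\sum_{k\in S}(\log w_k-y)-\sum_{k<l,\ k,l\in S}\kappa(\la_k-\la_l).
\end{gathered}
\end{equation}
The probability $P_y=W_y/\tau(y)$, with expectation $E_y$, is the determinantal process whose kernel is the matrix of $K_y=F(X-y)$ in the basis $\psi_k$. We define $\theta_k$ by
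\begin{equation}\label{b5}
P_y(k\in S)=\jap{K_y\psi_k,\psi_k}=:M_k(y)=F(\theta_k(y)).
\end{equation}
Thus $M_k$ decreases from $1$ to $0$ as $y$ passes the region where $\psi_k$ lives. Since $0<-M_k'=\jap{(K_y-K_y^2)\psi_k,\psi_k}\le M_k-M_k^2$, we have $-1\le\theta_k'<0$. We use $K_y$, $M_k$ and $\theta_k$ for infinite configurations too, and omit $y$ when it is zero.

\subsection{Removing an eigenvalue}
For every $\om\in\Omega$, inspection of matrix entries gives the bounded form of \eqref{b2}:
\begin{equation}\label{b6}
KL-LK=\ii g\bigl(\mathbf e\mathbf e^*-K(1-K)\bigr),\qquad \mathbf e=(u(x_j)^{1/2})_j .
\end{equation}
Compressing this identity to an eigenspace of $L$ shows that all eigenvalues are simple.

\begin{lemma}\label{lma.remove}
Let $\om\in\Omega$, $L\psi=\la\psi$ and $\norm\psi=1$. The compression of $(e^X,L)$ to $\psi^\perp$ is unitarily equivalent to the pair $(e^X,L)$ of a configuration $\om^\la\in\Omega$. In passing from $\om$ to $\om^\la$, the operator $B=1-K_y$ is replaced by
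\begin{equation}\label{b7}
\tilde B=B-\frac{(B\psi)(B\psi)^*}{\jap{B\psi,\psi}} .
\end{equation}
\end{lemma}

\begin{proof}
We may take $y=0$. Let $\tilde A$ be the compression of $A=e^X$, defined on $\Dom A\cap\psi^\perp$. We have $\tilde B\psi=0$, and on $\psi^\perp$ the operator $\tilde B$ is the inverse of $1+\tilde A$. Hence $\tilde A$ is self-adjoint and positive. As $\tilde B(1-\tilde B)$ is compact, $\tilde A$ has an orthonormal eigenbasis $h_j$, with eigenvalues $e^{\tilde x_j}$. Identity \eqref{b6} says that
\[
\jap{Lh,Ah'}-\jap{Ah,Lh'}+\ii g\jap{Ah,h'}=\ii g\,\beta(h)\overline{\beta(h')},\qquad h,h'\in\Dom A,
\]
for a linear functional $\beta$. If $h,h'\perp\psi$, then $A$ can be replaced by $\tilde A$, because $L$ preserves $\psi^\perp$. Taking $h=h'=h_j$, we can fix the phases so that $\beta(h_j)=e^{\tilde x_j/2}$. Taking $h=h_j$, $h'=h_i$, we find that $\tilde x_i\ne\tilde x_j$ and that $L$ has the required entries.
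\end{proof}

For finite $\om$, removal deletes the pair $(\la_k,w_k)$. In general, by \eqref{b7} and Appendix~A, it conditions the determinantal process on $k\notin S$.

\subsection{Particle--hole variables}
Let $\eta=\{(\la_k,\sigma_k,s_k)\}\subset\R\times\{\pm1\}\times\R$ be a countable set with distinct $\la_k$, and let $\sigma=\diag(\sigma_k)$. For finite sets $I$ put
\begin{gather*}
\sfC_{kl}=\frac{\ii g\,e^{(s_k+s_l)/2}}{\la_k-\la_l-\ii g(\sigma_k+\sigma_l)/2},\\
z(I)=\exp\Bigl(\sum_{k\in I}s_k-\sum_{k<l,\ k,l\in I}\sigma_k\sigma_l\,\kappa(\la_k-\la_l)\Bigr),\qquad Z(\eta)=\sum_Iz(I).
\end{gather*}
Cauchy's formula gives $z(I)=\det(-\sigma\sfC)_I$. Therefore, by Appendix~A,
\begin{equation}\label{b8}
1\le Z(\eta)\le\exp\Bigl(\sum_ke^{s_k}+\tfrac12\norm{\sfC}_{\rm HS}^2\Bigr).
\end{equation}

Call $\om\in\Omega$ \emph{regular} if $L$ has an eigenbasis $\psi_k$ and $\sum_ke^{-\abs{\theta_k}/4}<\infty$. In this case the determinantal process $P_y$ with kernel $K_y$ is concentrated on the sets $S$ which differ finitely from $\{k:\theta_k>0\}$. We call these sets \emph{admissible}.

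\begin{lemma}\label{lma.cavity}
Let $\om$ be regular and $S$ admissible. Then $P(S)>0$. Define $\eta=\eta(\om,S)$ by $\sigma_k=1-2\cdot\1_S(k)$ and $e^{s_k}=P(S\triangle\{k\})/P(S)$. Then $\sum e^{s_k/4}<\infty$, the matrix $\sfC$ is Hilbert--Schmidt, and with suitable phases of the $\psi_k$,
\begin{equation}\label{b9}
K=\frac{1+\sigma}2+(\sfC-\sigma)^{-1},\qquad
\frac{P_y(S\triangle I)}{P_y(S)}=z(I)\exp\Bigl(-y\sum_{k\in I}\sigma_k\Bigr).
\end{equation}
In particular, $P(S)=1/Z(\eta)$.
\end{lemma}

\begin{proof}
First suppose that $P(S)>0$, which holds for at least one $S$. Put $\Pi=\1_S$ and $\Pi'=1-\Pi$. The operator $K-\Pi$ is Hilbert--Schmidt with summable diagonal. By Appendix~A, $T=K-\Pi'$ is invertible. Moreover $Q=\sigma+T^{-1}$ is Hilbert--Schmidt and $P(S\triangle I)/P(S)=\abs{\det Q_I}$.

Multiply \eqref{b6} by $T^{-1}$ on both sides. Since $T^{-1}K(1-K)T^{-1}=\Pi Q-Q\Pi'$, we obtain
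\[
LQ-QL+\ii g(\Pi Q-Q\Pi')=\ii g\,\alpha\alpha^*,\qquad\alpha=T^{-1}\mathbf e .
\]
If $\alpha_k=0$, then $Q\psi_k=0$, and $\psi_k$ is an eigenvector of $K$ with eigenvalue $0$ or $1$. This is impossible. So we may choose the phases so that $\alpha_k>0$, and then $\alpha_k^2=\abs{Q_{kk}}=e^{s_k}$ and $Q=\sfC$. This proves \eqref{b9} for $y=0$, and shows that all admissible sets have positive probability.

For $h\in\Dom A$, the operator $Q$ maps $\Pi Ah-\Pi'h$ to $\Pi h+\Pi'Ah$. Hence replacing $A$ by $e^{-y}A$ replaces $Q$ by $e^{-y\sigma/2}Qe^{-y\sigma/2}$, which gives \eqref{b9} for all $y$. Finally, $e^{s_k}\le e^{-\abs{\theta_k}}/P(S)$ for all but finitely many $k$.
\end{proof}

\subsection{Explicit formula for $\mu_\rho$}\label{sec.formula}
By \eqref{b9}, the set $\eta$ determines the configuration. The numbers $F(x_j)$ are the eigenvalues of $K$, and the $p_j$ are the diagonal entries of $\diag(\la_k)$ in the eigenbasis of $K$. We denote this configuration by $\om(\eta)$. Let $\pi_r$ be the law of the Poisson process on $\R\times\{\pm1\}\times(-\infty,r]$ with intensity $n(\la)\,d\la\,ds$ for each sign.

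\begin{theorem}\label{thm.formula}
The configuration $\om(\eta)$ is defined $\pi_r$-almost surely, and for every continuous function $\Phi$ on $\Omega$,
\[
\boxed{\ \int\Phi\,d\mu_\rho=\lim_{r\to\infty}\frac{\int\Phi(\om(\eta))\,Z(\eta)^{-1}\,d\pi_r(\eta)}{\int Z(\eta)^{-1}\,d\pi_r(\eta)}\ }
\]
\end{theorem}

We can now make Theorem~\ref{thm.main}(iii) precise. Put $\ell=aN$ and $Y=[\ell/3,2\ell/3]$. The Gibbs measure in question is the probability measure on $N$-particle configurations which is proportional to $\det n(L)\prod dx_j\,dp_j$ on the container
\begin{equation}\label{b10}
\log w_k=\ell-(\ell-y_k)\gamma(\la_k),\qquad 0\le y_k\le\ell,\quad k=1,\dots,N.
\end{equation}
This is the box $[0,\ell]$ written in action-angle variables, as $y_k$ will turn out to be the approximate location of $\psi_k$. The assertion is that the law of $\om-y$, with $y$ uniform on $Y$, tends to $\mu_\rho$. Other kinds of walls are not considered here.

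\subsection{The structure of the rest of the paper}
Section~\ref{sec.c} states the key estimate, Theorem~\ref{thm.key}, and deduces Theorems~\ref{thm.main} and~\ref{thm.formula} from it. The remaining sections prove this estimate. Section~\ref{sec.d} studies the Lax matrix at time zero, Section~\ref{sec.e} locates its eigenvectors at time $t$, and Section~\ref{sec.f} carries out the shear argument.

\section{Identification of the limit}\label{sec.c}

\subsection{The key estimate}
Consider random $N$-particle configurations $\om\in\Omega$ with $N\to\infty$, and let $y$ be uniform on $Y$ and independent of everything else. We introduce two conditions.
\begin{enumerate}[\rm(A)]
\item For continuous $f$, we have $\E\sum_k\abs{M_k'(y)}f(\la_k)\to\int f\rho$.
\item There are random sets $\cG\subset\{1,\dots,N\}$ with $\E(N-\#\cG)=o(N)$ such that, for every continuous compactly supported $H\ge0$ on $\Omega\times\R^2$,
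\[
\E\sum_{k\in\cG}H(\om^{\la_k}-y,\la_k,\theta_k(y))\le\E\iint H(\om-y,\la,\theta)\,n(\la)\,d\la\,d\theta+o(1).
\]
\end{enumerate}

\begin{theorem}\label{thm.key}
Let $N=\lceil C_0t\rceil$, where $C_0$ is a sufficiently large constant. Take the first $N$ particles to the right of the origin under $\mu_0$, and let them evolve on their own for time $t$. The resulting configurations satisfy {\rm(A)} and {\rm(B)} as $t\to\infty$.

The Gibbs measures on \eqref{b10} also satisfy {\rm(A)} and {\rm(B)}, and so do their mirror images about $\ell/2$, with $\rho$ and $n$ reflected.
\end{theorem}

\subsection{The insertion identity}
\begin{lemma}\label{lma.ins}
Assume {\rm(A)} and {\rm(B)}, and let $\mu$ be a weak limit point of the laws of $\om-y$. Then $\mu$ is translation invariant, almost every ergodic component has density of states $\rho$, and almost every $\om$ is regular. For all Borel $H\geq0$,
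\begin{equation}\label{c1}
\E_\mu\sum_kH(\om^{\la_k},\la_k,\theta_k)=\E_\mu\iint H(\om,\la,\theta)\,n(\la)\,d\la\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
Translation invariance is clear. The sum in (A) equals $\Tr(u(X-y)f(L))$, which is a continuous function of $\om-y$. Hence $\mu$ has density of states $\rho$.

\emph{Step 1: eigenvectors lose no mass.}
Consider triples $(\om,\la,\psi)$ with $\abs\la\le R$, $L\psi=\la\psi$ and $\norm\psi\le1$. Regarding the values of $\psi$ as marks on the particles, we get a compact space for local convergence. Along a subsequence, the measures
\[
\nu_N=\E\sum_{k\in\cG}\abs{M_k'(y)}\,\delta_{(\om-y,\la_k,\psi_k)}
\]
converge to a measure $\nu$. Since $\int\abs{M_k'}=1$, including the indices outside $\cG$ would add only $o(1)$ to the mass.

Let $I_k$ be the interval where $\abs{\theta_k}\le T$. The points $y\notin I_k$ contribute $O(e^{-T})$ to $\nu_N$. By (B), $\E\sum_{k\in\cG}\abs{I_k\cap Y}\le CTN$ for large $N$. So the indices with $\abs{I_k\cap Y}\ge r$ contribute $O(T/r)$. Outside a set of mass $O(e^{-T}+T/r)+o(1)$ we therefore have
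\[
M_k(y-r)-M_k(y+r)\ge1-2e^{-T}.
\]
The left side is a continuous function of the triple and is at most $\norm\psi^2$. Letting $r\to\infty$ and then $T\to\infty$, we conclude that $\norm\psi=1$ for $\nu$-almost all triples.

\emph{Step 2: the inequality $\le$ in \eqref{c1}.}
The $(\om,\la)$-marginal of $\nu$ is $\mu(d\om)\Tr(u(X)\1_{d\la}(L))$. By Step 1 it is carried by eigenvalues. Since $u(X)$ is injective, $L$ has an eigenbasis $\mu$-almost surely, and $\nu=\E_\mu\sum_k\abs{M_k'(0)}\delta_{(\om,\la_k,\psi_k)}$ up to phases.

Put $B=1-K$. The functions $\Tr(B^i(1-B)L^j)$, where $i\ge1$ and $j\in\{0,1\}$, are continuous and separate the points of $\Omega$. By \eqref{b7}, removal changes each of them by a polynomial in $\jap{B\psi,\psi}^{-1}$ and finitely many numbers $\jap{B^iL^jB^{i'}\psi,\psi}$. Thus $\om^\la$ is continuous on the set of normalised triples, and so are $\theta(0)$ and $M'(0)$. Apply Fatou's lemma for $\nu_N\to\nu$ to the function $H/\abs{M'(0)}$ and use (B). This gives $\le$ in \eqref{c1}.

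Equivalently, \eqref{c1} holds with an additional factor $h(\om,\la,\theta)\in[0,1]$ on the right. The choice $H=e^{-\abs\theta/4}$ shows that $\om$ is almost surely regular. It remains to prove that $h=1$.

\emph{Step 3: the mean slope of $\theta$.}
Let $\rho_\om$ be the density of states of the ergodic component of $\om$, so that
\[
\int f\,d\rho_\om=\lim_{y\to\infty}y^{-1}\Tr\bigl((K_0-K_y)f(L)\bigr),\qquad\E_\mu\rho_\om=\rho.
\]
By \eqref{b7}, removal does not change $\rho_\om$. Apply \eqref{b3} with $z=\la-\ii\delta$ to the particles in $[0,y]$. The right side is $O(e^{y/2}/\delta)$. Taking logarithms and letting $y\to\infty$ and then $\delta\to0$, we find
\begin{equation}\label{c2}
\gamma_\om:=1-\kappa*\rho_\om\ge0 .
\end{equation}

For regular $\om$ and $\la$ not an eigenvalue, put $S_y=\{l:\theta_l(y)>0\}$ and
\[
\Theta_{\om,\la}(y)=-y+\log E_y\exp\Bigl(-\sum_l(\1_S-\1_{S_0})(l)\,\kappa(\la-\la_l)\Bigr).
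\]
The number $e^{\theta_k(y)}$ is the mean of $P_y(S\cup\{k\})/P_y(S)$ given $k\notin S$. So, by \eqref{b9}, $\theta_k$ differs from $\Theta_{\om^{\la_k},\la_k}$ by a constant. Let $\cA$ be the translation invariant set of pairs $(\om,\la)$ for which $\Theta$ is finite and $C^1$ with $-1\le\Theta'<0$. Then $h=0$ outside $\cA$. For $y>0$ we have
\[
\Theta_{\om,\la}(y)=-y+\sum_{l\in S_0\setminus S_y}\kappa(\la-\la_l)+\Theta_{\om-y,\la}(0).
\]
The sum runs over those $l$ for which the zero of $\theta_l$ lies in $(0,y]$. These zeros, marked by $\la_l$, have intensity $\rho_\om$, because $\int\abs{M_l'}=1$. The last term is stationary in $y$. Dividing by $y$ and using the ergodic theorem, we see that on $\cA$ the spatial mean of $\abs{\Theta'}$ equals $\gamma_\om(\la)$.

\emph{Step 4: equality.}
Take $H=f(\la)\1_\cA\abs{\Theta'(0)}u(\theta)$. At the point $(\om^{\la_k},\la_k,\theta_k)$ it equals $f(\la_k)\abs{M_k'(0)}$. By Steps 2 and 3 and by \eqref{c2}, for almost every $\la$,
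\[
\rho=n\,\E_\mu\int h\,\1_\cA\abs{\Theta'(0)}u(\theta)\,d\theta\le n\,\E_\mu(\1_\cA\gamma_\om)\le n\,\E_\mu\gamma_\om=n\gamma=\rho .
\]
Hence, where $n>0$, we have $h=1$ on $\cA$ and $\gamma_\om=0$ outside $\cA$. Repeating the computation with an additional factor depending on $\rho_\om$, we get $\rho_\om=n\gamma_\om$. The difference $\delta=\rho_\om-\rho$ then satisfies $\delta=-n\,\kappa*\delta$, so that
\[
\int_{n>0}\delta^2/n=-\int\delta\,(\kappa*\delta)\le0 .
\]
Thus $\rho_\om=\rho$ and $\gamma_\om=\gamma>0$. It follows that $\cA$ has full measure and that $h=1$.
\end{proof}

\subsection{Uniqueness}
\begin{lemma}\label{lma.uniq}
Let $\mu$ be a probability measure carried by regular configurations. Suppose that $\mu$ satisfies \eqref{c1}, and that its mirror image satisfies \eqref{c1} with $n(-\la)$ in place of $n(\la)$. Then $\mu$ is given by the formula of Theorem~\ref{thm.formula}.
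\end{lemma}

\begin{proof}
\emph{Step 1: Mecke's identity.}
Let $\bM=\E_\mu\sum_S\delta_{\eta(\om,S)}$, where the sum is over admissible sets. By Lemma~\ref{lma.cavity}, $Z^{-1}\bM$ is a probability measure whose image under $\eta\mapsto\om(\eta)$ is $\mu$.

Let $k\notin S$. Since removal is conditioning, $\eta(\om^{\la_k},S)$ is the set $\eta(\om,S)$ with its $k$-th point deleted. Furthermore,
\[
e^{\theta_k}=\sum_{I\ni k}z(I)\Big/\sum_{I\not\ni k}z(I),
\]
so $\theta_k-s_k$ depends only on $\la_k$ and $\eta(\om^{\la_k},S)$. We may therefore sum \eqref{c1} over $S$ and replace $d\theta$ by $ds$. The mirror image exchanges $S$ with its complement, and so handles the indices $k\in S$. With $\mathfrak m=n(\la)\,d\la\,ds$ for each sign, we obtain
\begin{equation}\label{c3}
\int\sum_{\zeta\in\eta}G(\zeta,\eta\setminus\{\zeta\})\,d\bM=\iint G(\zeta,\eta)\,d\mathfrak m(\zeta)\,d\bM,\qquad G\ge0 .
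\end{equation}

Let $\cB_r$ be the event that all $s_k\le r$. Almost every $\eta$ has finitely many points above each level. For $r'<r$, we apply \eqref{c3} $j$ times on the event that exactly $j$ points have $s_k>r'$, and sum over $j$. The conclusion is:
\begin{itemize}
\item[($*$)] $\bM|_{\cB_r}$ is obtained from $\exp(2(r-r')\int n)\,\bM|_{\cB_{r'}}$ by adding an independent Poisson process of intensity $\mathfrak m$ on $\{r'<s\le r\}$.
\end{itemize}

\emph{Step 2: $\bM(\cB_0)$ is finite.}
Let $\cT_r$ be the event that the points with $s_k\le-r$ satisfy $\sum e^{s_k/4}\le1$ and that their block of $\sfC$ has Hilbert--Schmidt norm at most $1$. By Lemma~\ref{lma.cavity}, these events increase to a set of full measure. Fix such a tail and add Poisson points on $\{-r<s\le0\}$. Since $n$ is bounded with compact support, the sum
\[
\sum_{k\text{ added}}e^{s_k/4}\Bigl(1+\sum_{l\ne k}e^{s_l/4}\abs{\la_k-\la_l}^{-1/2}\Bigr)
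\]
has expectation at most $C$, uniformly in $r$ and in the tail. This sum controls the right side of \eqref{b8}. Hence $Z\le C'$ with probability at least $1/2$. By ($*$),
\[
\bM(\cB_0\cap\cT_r)\le2C'\int Z^{-1}d\bM=2C',
\]
and so $\bM(\cB_0)<\infty$.

\emph{Step 3.}
We can now let $r'\to-\infty$ in ($*$). This gives $\bM|_{\cB_r}=\bM(\cB_0)e^{2r\int n}\,\pi_r$. The formula follows by letting $r\to\infty$ in the probability measure $Z^{-1}\bM$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm.main} and~\ref{thm.formula}}
Let $\om$ be the evolved finite system of Theorem~\ref{thm.key}. Velocities are bounded by $R$. So, for large $C_0$ and with probability tending to $1$, the particles near $Y$ at time $t$ have labels in $[N/4,3N/4]$. By \eqref{b1}, they are exponentially close to their counterparts in the infinite system. Since $\mu_t$ is translation invariant, it has the same limit points as the law of $\om-y$.

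By Lemma~\ref{lma.ins}, every limit point satisfies \eqref{c1}. So does its mirror image, because reflection commutes with the flow and preserves the Assumption. Lemma~\ref{lma.uniq} shows that the limit point is unique and is given by the stated formula. This proves convergence, Theorem~\ref{thm.formula} and (i).

The limit is carried by doubly infinite configurations, where the flow is continuous, so it is invariant under the flow. The rest of (ii) is contained in Lemma~\ref{lma.ins}. The same two lemmas, applied to the Gibbs measures, give (iii).\qed

\section{The Lax matrix at time zero}\label{sec.d}

From here on we prove Theorem~\ref{thm.key}. In this section $\om$ consists of the first $N$ particles to the right of the origin. We put $r_1=x_1$ and $r_j=x_j-x_{j-1}$. The variables $r_j,p_j$ are independent, and the density of $r_1$ is also piecewise Lipschitz with an exponential moment.

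\subsection{Localisation}
\begin{lemma}\label{lma.loc}
The measure $\rho$ has a bounded density, $\inf\gamma>0$, and
\begin{equation}\label{d1}
\E\sum_k\abs{\psi_k(i)}^{3/2}\abs{\psi_k(j)}^{1/2}\le Ce^{-c\abs{i-j}} .
\end{equation}
\end{lemma}

\begin{proof}
Boundedness of $\rho$ follows from spectral averaging \eqref{A1}.

\emph{Step 1.}
Fix the positions, and cut the configuration into blocks at the gaps longer than $D\ge8$. Let $\beta(i,j)$ be the number of cuts between $i$ and $j$. For a set of labels $\Lambda$ and real $\la$, put $G_\Lambda=(L_\Lambda-\la)^{-1}$. If $i$ lies in a block $B$ and $j$ does not, then
\[
G_\Lambda(i,j)=-\sum_{i'\in\Lambda\cap B,\ j'\in\Lambda\setminus B}G_\Lambda(i,i')\,L_{i'j'}\,G_{\Lambda\setminus B}(j',j).
\]
The last factor does not depend on the momenta in $B$, and \eqref{A2} bounds the half-moment of the first factor with respect to these momenta. Every pair $i',j'$ straddles one of the two cuts which bound $B$. Hence, whatever the length of $B$,
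\[
\sum_{i'\in B,\ j'\notin B}\abs{L_{i'j'}}^{1/2}e^{\beta(i',j')}\le C\sum_{i'\in B,\ j'\notin B} e^{-\abs{x_{i'}-x_{j'}}/8}\le Ce^{-D/8}.
\]
For large $D$, induction on $\#\Lambda$ shows that the mean of $\abs{G_\Lambda(i,j)}^{1/2}$ over the momenta is at most $Ce^{-\beta(i,j)}$. The variable $\beta(i,j)$ is binomial, with a positive parameter since $f_1$ has unbounded support. Therefore
\begin{equation}\label{d2}
\E\abs{G_\Lambda(i,j)}^{1/2}\le Ce^{-c\abs{i-j}},\qquad\la\in\R .
\end{equation}

\emph{Step 2.}
Let $\Lambda$ be the complement of $\{i\}$ and let $j\ne i$. Then $\psi_k(j)/\psi_k(i)$ is the value of $-\sum_{i'}G_\Lambda(j,i')L_{i'i}$ at $\la=\la_k$. This function of $\la$ does not depend on $p_i$. So \eqref{d1} follows from \eqref{A1} and \eqref{d2}.

\emph{Step 3.}
For real $z=\la$, the squared modulus of the left side of \eqref{b3} is $\exp\sum_k\kappa(\la-\la_k)$. By \eqref{d2},
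\[
\E\exp\tfrac14\Bigl(\sum_k\kappa(\la-\la_k)-(x_N-x_1)\Bigr)\le Ce^{-cN}.
\]
Jensen's inequality gives $\E\sum_k\kappa(\la-\la_k)\le(a-4c)N+C$. The measures $N^{-1}\E\sum_k\delta_{\la_k}$ converge to $a\rho$, as is seen from their moments. By Fatou's lemma, $\kappa*\rho\le1-4c/a$.
\end{proof}

\subsection{A typical event}
Let $\bar x_k=\jap{X\psi_k,\psi_k}$. Let $q_k$ be $\bar x_k$ plus an independent random variable of density $\frac12e^{-\abs x}$. \emph{We label the eigenvalues so that $q_1<\dots<q_N$.} The added noise makes this labelling stable under perturbation.

Let $\chi_j$ be the least of four numbers: the values at $r_j$ and $p_j$ of their densities, and the distances from $r_j$ and $p_j$ to the break points of these densities. By the Assumption, $\chi_j\le\delta$ with probability at most $C\delta^{1/2}$.

\begin{lemma}\label{lma.typ}
There is an event $\cE$, of probability tending to $1$, on which for all $j$, all $k\ne l$ and all intervals $J$:
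\begin{enumerate}[\rm(a)]
\item $\abs{x_k-ak}\le N^{2/3}$ and $\abs{\psi_k(j)}\le N^Ce^{-c\abs{x_j-x_k}}$;
\item $\abs{\la_k-\la_l}\ge N^{-20}$ and $\chi_j\ge N^{-20}$;
\item $\#\{k\le j:\la_k\in J\}=aj\int_J\rho+O(N^{4/5})$.
\end{enumerate}
Moreover, for $m\ge1$ and $r\ge N^{-20}$,
\begin{equation}\label{d3}
\E\,\1_\cE\,\#\{(k,l):0<\abs{k-l}\le m,\ \abs{\la_k-\la_l}\le r\}\le CNmr\log^4N .
\end{equation}
\end{lemma}

\begin{proof}
With probability tending to $1$, the first bound in (a) holds, $\abs{x_i-x_j}\le C(\abs{i-j}+\log N)$, and $q_k-\bar x_k=O(\log N)$. Let $\abs{\psi_k}$ be maximal at $j_k$. By \eqref{d1} and Markov's inequality we may also assume that $\abs{\psi_k(j)}\le N^Ce^{-c\abs{j-j_k}}$. Then $q_k=x_{j_k}+O(\log N)$. As the matrix $\abs{\psi_k(j)}^2$ is doubly stochastic, $\#\{k:j_k\le j\}=j+O(\log N)$. Hence $j_k=k+O(\log N)$, which gives (a). Part (b) follows from \eqref{A3} and a union bound.

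By (a), the count in (c) equals $\sum_{i\le j}\1_J(L)_{ii}+O(\log N)$. Squeeze $\1_J$ between two functions with slopes at most $N^{1/5}$ whose $\rho$-integrals differ by $O(N^{-1/5})$. By Jackson's theorem, these functions lie within $O(N^{-1/5})$ of polynomials of degree at most $N^{2/5}$ on $[-2R,2R]$. Deleting the entries of $L$ with $\abs{i-j}>\log^2N$ causes a negligible error. The diagonal entries of the polynomials in $L$ are then bounded, stationary away from the ends, and have dependence range $O(N^{2/5}\log^2N)$. Hoeffding's inequality and a union bound over $j$ and a grid of intervals give (c).

For \eqref{d3}, take an interval $I$ of $2m$ labels and enlarge it by $\log^2N$ on each side to an interval $I'$. By (a), the restrictions to $I'$ of the $\psi_k$, $k\in I$, are orthonormal eigenvectors of $L_{I'}$ up to errors $O(N^{-100})$. So $\#\{k\in I:\la_k\in J\}$ is at most the number of eigenvalues of $L_{I'}$ within $N^{-50}$ of $J$. Apply \eqref{A3} and sum over $O(N/m)$ intervals $I$ and $O(1/r)$ intervals $J$ of length $2r$.
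\end{proof}

\subsection{Moving one eigenvalue}
Put
\begin{equation}\label{d4}
\varphi_k=\log w_k-\sum_{l>k}\kappa(\la_k-\la_l).
\end{equation}
We use $\varpi=(\la_k,\varphi_k,q_k)_{k\le N}$ as coordinates for the initial data. By Theorem~\ref{thm.Ru}, their law has a Lebesgue density $\mathbf f(\varpi)$ on $\{q_1<\dots<q_N\}$. It is the product of the densities of all $r_j$ and $p_j$ and of the factors $\frac12e^{-\abs{q_k-\bar x_k}}$. In these coordinates the weights \eqref{b4} at time $t$ are given by
\begin{equation}\label{d5}
\log W_y(S)=\sum_{k\in S}(\varphi_k+t\la_k-y)+\sum_{k<l,\ k\in S,\ l\notin S}\kappa(\la_k-\la_l).
\end{equation}
We call the pairs in the last sum \emph{inversions}. Given the rest of $S$, the probability that $k\in S$ is $F(\xi_k(S))$, where
\begin{equation}\label{d6}
\xi_k(S)=\varphi_k+t\la_k-y+\sum_{l\ne k}\bigl(\1_{l>k}-\1_S(l)\bigr)\kappa(\la_k-\la_l).
\end{equation}
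Let $\varpi^{k,\zeta}$ be $\varpi$ with $\la_k$ replaced by $\la_k+\zeta$, and fix
\[
\eps=N^{-1/100}.
\]

\begin{lemma}\label{lma.move}
Let $\varpi\in\cE$.
\begin{enumerate}[\rm(i)]
\item We have $\varphi_k=x_k+O(\log^2N)$.
\item Let $\abs\zeta\le2\eps$. Suppose that $\chi_j\ge\eps^{1/4}$ for $\abs{j-k}\le\log^2N$, and that
\begin{equation}\label{d7}
\sum_{l\ne k}\frac{\abs{\kappa(\la_k+\zeta-\la_l)-\kappa(\la_k-\la_l)}}{\abs{l-k}}\le\eps^{1/2}.
\end{equation}
Then $\mathbf f(\varpi^{k,\zeta})=(1+O(\eps^{1/5}))\,\mathbf f(\varpi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.}
Here $t=0$. Put $S^0=\{l:x_l>y\}$. Let $D=D(S)\ge1$ be the least number such that $\abs{x_l-y}\le D$ for all $l\in S\triangle S^0$. Then $\#(S\triangle S^0)\le CD$, and by \eqref{b5} and Lemma~\ref{lma.typ}(a),
\begin{equation}\label{d8}
P_y(D>r)\le N^Ce^{-cr}.
\end{equation}
Take $y=x_k\pm C'\log N$, so that $M_k(y)=E_yF(\xi_k)$ is close to $0$ or to $1$ respectively. By \eqref{d8} and Lemma~\ref{lma.typ}(b), $\xi_k=\varphi_k-y+O(\log^2N)$ with probability at least $1/2$. This proves (i).

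\emph{Step 2: the weights.}
Tildes will refer to $\varpi^{k,\zeta}$. Both members of an inversion satisfy $\abs{x_l-y}\le D$. By \eqref{d5} and \eqref{d7}, we have $\abs{\log(\tilde W_y/W_y)}\le C\eps^{1/2}D$, and $\tilde W_y(S)=W_y(S)$ unless $D\ge\abs{y-x_k}$. So \eqref{d8} gives
\begin{equation}\label{d9}
\begin{gathered}
E_y\bigl(D\,\abs{\tilde W_y/W_y-1}\bigr)+\eps P_y(D\ge\abs{y-x_k})\le C\delta(y),\\
\delta(y):=\eps^{1/2}\min\bigl(\log^2N,\ N^Ce^{-c\abs{y-x_k}}\bigr).
\end{gathered}
\end{equation}
Since $\tilde{\bar x}_l-\bar x_l=\int(\tilde M_l-M_l)\,dy$, it follows that
\[
\sum_l\abs{\tilde{\bar x}_l-\bar x_l}\le C\int\sum_SD\,\abs{\tilde P_y(S)-P_y(S)}\,dy\le C\eps^{1/2}\log^4N .
\]

\emph{Step 3: positions and momenta.}
The particles are separated by $d$. So for small complex $z$, the product in \eqref{b4} satisfies $\abs{\tau(x_j+\ii\pi+z)}\ge c\abs z\,\tau(x_j+\operatorname{Re}z)$. At the same point, $\abs{\tilde\tau-\tau}\le C\delta(x_j)\,\tau(x_j+\operatorname{Re}z)$ by \eqref{d9}. Rouch\'e's theorem gives $\tilde x_j-x_j=O(\delta(x_j))$.

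Next, $\sum_S(-1)^{\#S}W_y(S)$ vanishes at $y=x_j(t)$. Differentiating at $t=0$, we get
\[
p_j=\frac{E_{x_j}\bigl[(-1)^{\#S}\sum_l(\1_S-\1_{S^0})(l)\,\la_l\bigr]}{E_{x_j}\bigl[(-1)^{\#S}\sum_l(\1_S-\1_{S^0})(l)\bigr]} .
\]
The denominator has modulus $\frac12\prod_{i\ne j}\abs{\tanh\frac{x_i-x_j}2}\ge c$. The same formula, with the same set $S^0$, holds for $\tilde p_j$. By \eqref{d8}, \eqref{d9} and the bound on $\tilde x_j-x_j$, the numerator and the denominator change by $O(\delta(x_j)\log^2N)$.

Thus all $r_j,p_j$ change by $O(\eps^{1/2}\log^4N)$, and by $O(N^{-100})$ when $\abs{j-k}>\log^2N$. Together with Step 2 and the lower bounds on $\chi_j$, this proves (ii).
\end{proof}

\section{The eigenvectors at time $t$}\label{sec.e}

\subsection{The effective velocity}
The operator $v\mapsto\gamma v+\kappa*(\rho v)$ is self-adjoint in $L^2(\rho)$ and is bounded below by $\inf\gamma>0$. Hence the equation
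\begin{equation}\label{e1}
\gamma(\la)v(\la)+\kappa*(\rho v)(\la)=\la
\end{equation}
has a unique solution, which the equation itself extends to a continuous function on $\R$.

\begin{lemma}\label{lma.v}
The function $v$ is locally $C^{1,1/2}$, and
\[
\gamma(\la)v'(\la)=\Gamma(\la):=1+\int\kappa'(\la-x)\bigl(v(\la)-v(x)\bigr)\rho(x)\,dx .
\]
Moreover, $\Gamma\ne0$ almost everywhere.
\end{lemma}

\begin{proof}
\emph{Step 1.}
Convolution with $\kappa$ takes bounded compactly supported functions to $C^{1/2}$. So $\gamma$ and $v$ are locally $C^{1/2}$. Fix $\la_0$ and put $v_0=v(\la_0)$. By \eqref{e1},
\[
\gamma(\la)(v(\la)-v_0)=\la-\la_0+\int\bigl(\kappa(\la-x)-\kappa(\la_0-x)\bigr)(v_0-v(x))\rho(x)\,dx .
\]
Split the integral at $\abs{x-\la_0}=2\abs{\la-\la_0}$ and use $\kappa^{(j)}(x)=O(\abs x^{-j})$, $j\geq1$. The right side is then seen to be $\Gamma(\la_0)(\la-\la_0)+O(\abs{\la-\la_0}^{3/2})$, locally uniformly. This proves the first assertion.

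\emph{Step 2.}
Let $\la_0$ be a non-isolated zero of $\Gamma$, so that $v(x)-v_0=O(\abs{x-\la_0}^{3/2})$. If $\la$ is another zero, the same splitting gives
\[
0=\Gamma(\la)-\Gamma(\la_0)=(\la-\la_0)\int\kappa''(\la_0-x)(v_0-v(x))\rho(x)\,dx+o(\la-\la_0).
\]
Hence the last integral vanishes.

The function $\kappa'$ is rational, with poles at $0$ and $\pm\ii g$. So $G_0=\kappa'*\rho$ and $G_1=\kappa'*(\rho v)-1$ are holomorphic in the strip $0<\operatorname{Im}z<g$. Put
\[
\Psi(z)=v_0G_0(z)-G_1(z)=1+\int\kappa'(z-x)(v_0-v(x))\rho(x)\,dx .
\]
Let $z\to\la_0$ non-tangentially and let $r=\abs{z-\la_0}$. By the above, $\Psi'=O(r^{1/2})$ and $\Psi=O(r^{3/2})$. Also $G_0=O(\abs{\log r})$ and $G_0'=O(1/r)$. Therefore
\[
G_0G_1'-G_1G_0'=\Psi G_0'-G_0\Psi'\to0 .
\]
Suppose that $\Gamma$ vanishes on a set of positive measure. Then the left side vanishes identically, by the Luzin--Privalov uniqueness theorem \cite{Ko}. Since $G_0\not\equiv0$, the function $G_1$ is a multiple of $G_0$. But $G_0\to0$ and $G_1\to-1$ as $\operatorname{Re}z\to\infty$, a contradiction.
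\end{proof}

\subsection{Rigidity}
Take $C_0$ so large that $t\sup_{[-R,R]}\abs v\le\ell/10$. Put
\[
y_k=ak+tv(\la_k),\qquad S^*=S^*(y)=\{l:y_l>y\},\qquad m=N^{0.92}.
\]
We say that $l$ is \emph{far} from $y$ if $\abs{y_l-y}\ge m$, and \emph{near} otherwise. Divide $[-R,R]$ into $O(N^{1/10})$ equal intervals and use Lemma~\ref{lma.typ}(c). On $\cE$, for all $y$ and all intervals $J$, this gives
\begin{equation}\label{e2}
\#\{l\in S^*:\la_l\in J\}=\int_J\bigl|\{x\in[0,\ell]:x+tv(\la)>y\}\bigr|\,\rho(\la)\,d\la+O(N^{0.9}).
\end{equation}
By Lemma~\ref{lma.typ}(b), we may replace $\kappa$ in \eqref{d6} by $\hat\kappa=\min(\kappa,\kappa(N^{-20}))$, which has total variation $O(\log N)$. For $y\in[\ell/4,3\ell/4]$, Lemma~\ref{lma.move}(i), \eqref{e2} and \eqref{e1} then yield
\begin{equation}\label{e3}
\begin{split}
\xi_k(S^*)&=ak+t\la_k-y+\int(y-ak-tv(x))\,\kappa(\la_k-x)\rho(x)\,dx+O(N^{0.9}\log N)\\
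&=\gamma(\la_k)(y_k-y)+O(N^{0.9}\log N).
\end{split}
\end{equation}

\begin{lemma}\label{lma.rigid}
Let $\varpi\in\cE$, let $N$ be large and let $y\in[\ell/4,3\ell/4]$. At time $t$, with $P_y$-probability at least $1-\exp(-N^{0.9})$, the set $S$ agrees with $S^*$ at all far indices. This remains true if one eigenvalue is removed and each $\log w_l$ is changed by $O(\log N)$.
\end{lemma}

\begin{proof}
The allowed modifications do not affect \eqref{e2} or \eqref{e3}. Put $e_l=(\1_S-\1_{S^*})(l)$ and $j=\#(S\triangle S^*)$. Then
\[
\log\frac{W_y(S)}{W_y(S^*)}=\sum_le_l\,\xi_l(S^*)-\sum_{k<l}e_ke_l\,\kappa(\la_k-\la_l).
\]
At the points $\la_k-\la_l$, the function $\kappa$ differs by at most $N^{-20}$ from the positive definite function $\log\frac{\la^2+g^2}{\la^2+N^{-60}}$. So the quadratic term, with its sign, is at most $Cj\log N$.

By \eqref{e2}, at most $C(r+N^{0.9})$ indices have $\abs{y_l-y}\le r$. If $j\ge N^{0.91}$, then \eqref{e3} and $\inf\gamma>0$ show that the whole expression is at most $-cj^2$. There are at most $N^j$ sets with a given $j$, so $P_y(j\ge N^{0.91})\le e^{-N}$.

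If $j\le N^{0.91}$, then $\xi_l(S)=\xi_l(S^*)+O(N^{0.91}\log N)$. So, given the rest of $S$, a far index is in the wrong state with probability at most $e^{-cm}$.
\end{proof}

\section{Completing the proof of Theorem~\ref{thm.key}}\label{sec.f}

The expression in (A) equals $\abs Y^{-1}\,\E\sum_kf(\la_k)(M_k(\ell/3)-M_k(2\ell/3))$. So (A) follows from Lemma~\ref{lma.rigid} and \eqref{e2}. We turn to (B).

\subsection{Dependence on the weights}
Put $U_\om(y)=\sum_j(1,p_j)\,u(x_j-y)\in\R^2$. This function is meromorphic in $y$, and its poles determine $\om$. Hence $\int_0^1\abs{U_\om-U_{\om'}}\,dy$ is a metric which gives the topology of the compact space $\Omega$. For finite $\om$, \eqref{b4} gives
\begin{equation}\label{f1}
U_\om=(\partial_y^2,\,-\partial_y\partial_t)\log\tau=\Bigl(\operatorname{Var}_y\#S,\ \operatorname{Cov}_y\bigl(\#S,\textstyle\sum_{k\in S}\la_k\bigr)\Bigr).
\end{equation}

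\begin{lemma}\label{lma.lip}
For finite $\om\in\Omega$ and every $l$, we have $\int_\R\abs{\partial U_\om/\partial\log w_l}\,dy\le C$.
\end{lemma}

\begin{proof}
Since $\partial\log\tau/\partial\log w_l=M_l$, we must bound the total variations in $y$ of $\partial_yM_l$ and $\partial_tM_l$. The first function is $-\sum_j\abs{\psi_l(j)}^2u(x_j-y)$, so its variation is at most $1/2$. In the eigenbasis of $L$ we have $\dot A=\frac12(LA+AL)$, whence
\[
\partial_tM_l=\operatorname{Re}\sum_{i,j}\overline{\psi_l(i)}\,\bigl(1-F(x_i-y)\bigr)L_{ij}F(x_j-y)\,\psi_l(j).
\]
Its variation is at most $2\sum\abs{\psi_l(i)L_{ij}\psi_l(j)}\le C$, by Schur's test.
\end{proof}

\subsection{Good indices}
Let $C_1$ be a large constant, and let $\delta_N\to0$ sufficiently slowly. Put $I_k=-\sign\Gamma(\la_k)\cdot[\eps,2\eps]$. We declare that $k\in\cG$ if $\varpi\in\cE$ and the following conditions hold:
\begin{enumerate}
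\item[(G1)] $\abs{\Gamma(\la_k)}\ge1/\log N$;
\item[(G2)] the sum of $\abs{\la_k-\la_l}^{-1}$ over $l\ne k$ with $\abs{y_l-y_k}\le C_1\eps N$ is at most $\eps^{1/2}N$;
\item[(G3)] for all $\zeta\in I_k$ outside a set of measure $\delta_N\eps$, we have $\mathbf f(\varpi^{k,\zeta})\ge(1-\delta_N)\mathbf f(\varpi)$ and $\varpi^{k,\zeta}\in\cE$.
\end{enumerate}

\begin{lemma}
We have $\E(N-\#\cG)=o(N)$.
\end{lemma}

\begin{proof}
For (G1), use Lemmas~\ref{lma.v} and~\ref{lma.typ}(c).

In (G2), split the sum dyadically in $\abs{\la_k-\la_l}$. By \eqref{e2}, the distances above $\eps$ contribute $O(\eps N\log N)$. For smaller distances we have $\abs{l-k}\le C\eps N$. By \eqref{d3}, these contribute $O(\eps N\log^5N)$ on average over $k$ and $\varpi$. Markov's inequality applies.

For (G3), note that $\abs{\kappa(x)-\kappa(x')}\le2\bigl|\log\abs{x/x'}\bigr|$. So the mean over $\abs\zeta\le2\eps$ of the numerator in \eqref{d7} is at most $C(\eps/\abs{\la_k-\la_l})^{3/4}$. By \eqref{d3}, the mean of the left side of \eqref{d7} over $\varpi\in\cE$, $k$ and $\zeta$ is $O(\eps^{3/4}\log^5N)$. Hence the hypotheses of Lemma~\ref{lma.move}(ii) hold for all but a fraction $o(1)$ of the triples $(\varpi,k,\zeta)$. Finally, for fixed $k$ and $\zeta$, the event that $\mathbf f(\varpi^{k,\zeta})\ge\frac12\mathbf f(\varpi)$ and $\varpi^{k,\zeta}\notin\cE$ is at most twice as likely as the complement of $\cE$.
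\end{proof}

\subsection{Proof of (B)}
Let $H$ vanish for $\abs\theta>T$. All configurations are now taken at time $t$.

\emph{Step 1: change of variables.}
For a point $\varpi$, let $\varpi[\la]$ be $\varpi$ with $\la_k$ replaced by $\la$. Denote the corresponding objects by $\om[\la]$, $\theta_k(y;\la)$ and $y_k[\la]$. Let $J_k$ be the set of $\la$ such that $k$ is good for $\varpi[\la]$ and $\la_k-\la\in I_k(\varpi[\la])$.

We average over $\zeta\in I_k$, use (G3), and take the moved point as the new integration variable. The left side of (B) is then at most
\begin{equation}\label{f2}
(1+o(1))\,\E\,\1_\cE\sum_k\frac1\eps\int_{J_k}H\bigl(\om[\la]^\la-y,\ \la,\ \theta_k(y;\la)\bigr)\,d\la .
\end{equation}

Fix $\varpi\in\cE$ and $k$ with $J_k\ne\emptyset$; the estimates below are uniform in these. Write $\Gamma_k=\Gamma(\la_k)$. By (G1) and H\"older continuity, $\abs{\Gamma_k}\ge1/(2\log N)$, and $\Gamma=(1+o(1))\Gamma_k$ within distance $2\eps$ of $\la_k$. If the integrand in \eqref{f2} is non-zero, then $\abs{y_k[\la]-y}<m$ by Lemma~\ref{lma.rigid}. So $y$ belongs to an interval of the form
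\begin{equation}\label{f3}
Y_k=y_k+\eps t\abs{v'(\la_k)}\,[1-o(1),\,2+o(1)].
\end{equation}
In particular, for $\varpi$ itself the index $k$ is far from $y$ and $k\notin S^*$.

\emph{Step 2: $\theta_k$ is almost linear in $\la$.}
Let $\la,\la'\in J_k$ both satisfy $\abs{\theta_k(y;\cdot)}\le T$. We claim that
\begin{equation}\label{f4}
\theta_k(y;\la)-\theta_k(y;\la')=(1+o(1))\,t\,\Gamma_k\,(\la-\la')+o(1).
\end{equation}
We have $e^{\theta_k}=\sum_{S\ni k}W_y(S)/\sum_{S\not\ni k}W_y(S)$. By the last part of Lemma~\ref{lma.rigid}, for both $\la$ and $\la'$ we may restrict each sum to the sets which agree with $S^*$ at the far indices $l\ne k$. The relative error is $o(1)$. Put
\[
\Delta_l=\kappa(\la-\la_l)-\kappa(\la'-\la_l),\qquad\abs{\Delta_l}\le2\abs{\la-\la'}\Bigl(\frac1{\abs{\la-\la_l}}+\frac1{\abs{\la'-\la_l}}\Bigr).
\]
By (G2) for $\la$ and $\la'$, the sum of $\abs{\Delta_l}$ over the indices with $\abs{y_l-y}\le C_1\eps N/2$ is $O(\eps^{1/2}N\abs{\la-\la'})$. These include all near indices. So, by \eqref{d5}, up to errors allowed in \eqref{f4} its left side equals
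\[
t(\la-\la')+\sum_{l\ne k}\bigl(\1_{l>k}-\1_{S^*}(l)\bigr)\Delta_l .
\]

If a coefficient here is non-zero, then $l$ and $k$ have changed order between times $0$ and $t$, up to an error $m$. If in addition $\abs{\la_l-\la_k}\le4\eps$, then $\abs{y_l-y}\le C\eps N$, because $v$ is Lipschitz. For large $C_1$, these terms can also be dropped. To the remaining sum we apply the mean value theorem, Lemma~\ref{lma.typ}(c) and \eqref{e2}. For some $\la''$ between $\la$ and $\la'$, it equals $\la-\la'$ times
\[
\int_{\abs{x-\la_k}>4\eps}(y-ak-tv(x))\,\kappa'(\la''-x)\rho(x)\,dx+O(N^{0.9}/\eps).
\]
Since $y-ak=tv(\la'')+O(\eps N)$, this is $t(\Gamma(\la'')-1)+O(\eps N\log N)$. This proves \eqref{f4}.

\emph{Step 3: the background does not move.}
We claim that, for all $y\in Y_k\cap Y$ outside a set of measure $o(\abs{Y_k})$, the distance from $\om[\la]^\la-y$ to $\om-y$ is $o(1)$, simultaneously for all $\la\in J_k$.

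By \eqref{d4}, the configuration $\om[\la]^\la$ is obtained from $\om^{\la_k}$ by adding
\[
\hat\kappa(\la-\la_l)-\hat\kappa(\la_k-\la_l)
\]
to $\log w_l$ for every $l<k$. Let $\cN$ be the set of $l$ with $\abs{y_l-y_k}\le C_1\eps N$. It contains every index which is near a point of $Y_k+[0,1]$. For \emph{all} $\la$ with $\abs{\la-\la_k}\le2\eps$, define $\hat\om(\la)$ by making the same change only for $l\in\cN$, $l<k$.

Conditionally on agreement with $S^*$ at the far indices, the laws $P_y$ of $\hat\om(\la)$ and $\om[\la]^\la$ coincide. So do those of $\hat\om(\la_k)=\om^{\la_k}$ and $\om$, since $k$ is far and $k\notin S^*$. By Lemma~\ref{lma.rigid} and \eqref{f1}, in both cases the functions $U$ differ by $o(1)$ on $(Y_k\cap Y)+[0,1]$.

It remains to compare $\hat\om(\la)$ with $\hat\om(\la_k)$. By Lemma~\ref{lma.lip},
\[
\int_\R\sup_\la\abs{U_{\hat\om(\la)}-U_{\hat\om(\la_k)}}\,dy\le C\sum_{l\in\cN}\int_{\abs{\la-\la_k}\le2\eps}\abs{\hat\kappa'(\la-\la_l)}\,d\la .
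\]
Each integral on the right is $O(\log N)$, and it is $O(\eps/\abs{\la_l-\la_k})$ if $\abs{\la_l-\la_k}>4\eps$. By \eqref{e2}, for $r\ge\eps$ there are $O(\eps Nr)$ indices $l\in\cN$ with $\abs{\la_l-\la_k}\le r$. So the sum is $O(\eps^2N\log N)=o(\abs{Y_k})$. The claim follows by Markov's inequality.

\emph{Step 4: summation.}
By \eqref{f4}, those $\la\in J_k$ for which $\theta_k(y;\la)$ lies in a subinterval of $[-T,T]$ of length $r$ form a set of diameter at most $(r+o(1))/(t\abs{\Gamma_k})$. We combine this with Step 3 and the uniform continuity of $H$. The errors add up to $o(1)$, because $\abs{Y_k}\le C\eps t\abs{\Gamma_k}$. Thus \eqref{f2} is at most
\[
\E\,\1_\cE\sum_k\frac{\1_{Y_k}(y)}{\eps t\abs{\Gamma_k}}\int H(\om-y,\la_k,\theta)\,d\theta+o(1),
\]
where the sum is over $k$ with $\abs{\Gamma_k}\ge1/(2\log N)$.

Divide $[-R,R]$ into intervals $J$ of length about $\log^{-3}N$. On each interval which contributes, $v'$ and $\Gamma$ are constant up to a factor $1+o(1)$. By \eqref{e2} and \eqref{f3}, the number of $k$ with $\la_k\in J$ and $y\in Y_k$ is at most
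\[
(1+o(1))\,\eps t\abs{v'}\int_J\rho+O(N^{0.9}).
\]
Since $\rho\abs{v'}/\abs\Gamma=\rho/\gamma=n$, we obtain the right side of (B).

\subsection{The Gibbs measures}
By Theorem~\ref{thm.Ru}, under the Gibbs measure on \eqref{b10} the variables $\la_k$ and $y_k$, labelled at random, are independent. The $\la_k$ have density $a\rho$ and the $y_k$ are uniform on $[0,\ell]$. With probability tending to $1$, the eigenvalues are $N^{-20}$-separated and \eqref{e2} holds with $t=0$. Then
\[
\xi_k(S^*)=\log w_k-y-(\ell-y)\,\kappa*\rho(\la_k)+O(N^{0.9}\log N)=\gamma(\la_k)(y_k-y)+O(N^{0.9}\log N).
\]
These are the only facts used in the proof of Lemma~\ref{lma.rigid}, so that lemma and (A) hold.

For (B), let $\cG$ consist of all indices. The configuration $\om^{\la_k}$ does not depend on $w_k$, and neither does $\theta_k-\log w_k$. So the $k$-th term on the left of (B) is at most
\[
\E\,\frac1{\ell\gamma(\la_k)}\int H(\om^{\la_k}-y,\la_k,\theta)\,d\theta .
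\]
The integrand does not depend on $y_k$, so we may multiply it by $4\cdot\1_{y_k<\ell/4}$. On this event, Lemma~\ref{lma.rigid} and \eqref{f1} allow us to replace $\om^{\la_k}$ by $\om$. Summing over $k$ with the help of \eqref{e2} gives (B).

For the mirror image, removal means conditioning on $k\in S$. The result is again independent of $w_k$, and the same argument works with $4\cdot\1_{y_k>3\ell/4}$. This proves Theorem~\ref{thm.key}.\qed

\appendix
\section{Probabilistic background}

\subsection{Random diagonal perturbations}
Let $L=L_0+\diag(p_j)$, where $L_0$ is a fixed Hermitian matrix of size $N$, and the $p_j$ are independent with a bounded density $f_2$. Let $\E_i$ and $\E_{ij}$ denote averages over the indicated momenta. The following bounds hold with constants depending only on $f_2$:
\begin{align}
\E_i\,f(L)_{ii}&\le C\int f(\la)\,d\la\qquad(f\ge0\text{ independent of }p_i),\label{A1}\\
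\E_{ij}\abs{(L-\la)^{-1}_{ij}}^{1/2}&\le C\qquad(\la\in\R),\label{A2}\\
\E\bigl[\Tr\1_J(L)\,(\Tr\1_J(L)-1)\bigr]&\le C(N\abs J)^2\qquad(J\text{ an interval}).\label{A3}
\end{align}
For the first two, see \cite{AM,AW}; the bound \eqref{A1} also holds for bounded operators. The third is Minami's estimate \cite{Mi}, in the form for general $L_0$ given in \cite{CGK}.

\subsection{Determinantal processes}
An operator $0\le K\le1$ on the $\ell^2$ space of a countable set defines a random subset $S$ with $P(I\subset S)=\det K_I$ for finite $I$, see \cite{Ly}. The complement of $S$ has kernel $1-K$. Conditioning on $k\in S$ gives the kernel $K_{ij}-K_{ik}K_{kj}/K_{kk}$. For a fixed set $S'$, the probability that $S$ and $S'$ agree on $I$ is $\abs{\det(K-1+\1_{S'})_I}$.

Let $Q$ be a Hilbert--Schmidt matrix with absolutely summable diagonal. As $I$ exhausts the index set, $\det(1+Q)_I$ converges to $\det_2(1+Q)\exp\sum Q_{kk}$. This limit is non-zero exactly when $1+Q$ is invertible, and $\abs{\det_2(1+Q)}\le\exp\frac12\norm Q_{\rm HS}^2$. See \cite[Chapter~9]{Si}.

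\begin{thebibliography}{99}

\bibitem{A1} A.~Aggarwal, \emph{Asymptotic scattering relation for the Toda lattice}, arXiv:2503.08018.

\bibitem{A2} A.~Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.

\bibitem{AN1} A.~Aggarwal, M.~Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.

\bibitem{AN2} A.~Aggarwal, M.~Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.

\bibitem{AM} M.~Aizenman, S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem{AW} M.~Aizenman, S.~Warzel, \emph{Random operators}, Amer. Math. Soc., 2015.

\bibitem{BPT} C.~Boldrighini, A.~Pellegrinotti, L.~Triolo, \emph{Convergence to stationary states for infinite harmonic systems}, J. Stat. Phys. \textbf{30} (1983), 123--155.

\bibitem{BO} A.~Borodin, G.~Olshanski, \emph{Distributions on partitions, point processes, and the hypergeometric kernel}, Comm. Math. Phys. \textbf{211} (2000), 335--358.

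\bibitem{CRM} F.~Calogero, O.~Ragnisco, C.~Marchioro, \emph{Exact solution of the classical and quantal one-dimensional many-body problems with the two-body potential $V_a(x)=g^2a^2/\sinh^2(ax)$}, Lett. Nuovo Cimento \textbf{13} (1975), 383--387.

\bibitem{CGK} J.-M.~Combes, F.~Germinet, A.~Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. \textbf{135} (2009), 201--216.

\bibitem{DS} R.~L.~Dobrushin, Yu.~M.~Sukhov, \emph{Time asymptotics for some degenerate models of evolution of systems with an infinite number of particles}, J. Soviet Math. \textbf{16} (1981), 1277--1340.

\bibitem{Ko} P.~Koosis, \emph{Introduction to $H_p$ spaces}, 2nd ed., Cambridge University Press, 1998.

\bibitem{LST} R.~S.~Leite, N.~C.~Saldanha, C.~Tomei, \emph{An atlas for tridiagonal isospectral manifolds}, Linear Algebra Appl. \textbf{429} (2008), 387--402.

\bibitem{Ly} R.~Lyons, \emph{Determinantal probability measures}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{98} (2003), 167--212.

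\bibitem{Me} J.~Mecke, \emph{Station\"are zuf\"allige Ma{\ss}e auf lokalkompakten Abelschen Gruppen}, Z. Wahrsch. Verw. Gebiete \textbf{9} (1967), 36--58.

\bibitem{Mi} N.~Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. \textbf{177} (1996), 709--725.

\bibitem{OP} M.~A.~Olshanetsky, A.~M.~Perelomov, \emph{Classical integrable finite-dimensional systems related to Lie algebras}, Phys. Rep. \textbf{71} (1981), 313--400.

\bibitem{RDYO} M.~Rigol, V.~Dunjko, V.~Yurovsky, M.~Olshanii, \emph{Relaxation in a completely integrable many-body quantum system}, Phys. Rev. Lett. \textbf{98} (2007), 050405.

\bibitem{Ru} S.~N.~M.~Ruijsenaars, \emph{Action-angle maps and scattering theory for some finite-dimensional integrable systems. I. The pure soliton case}, Comm. Math. Phys. \textbf{115} (1988), 127--165.

\bibitem{Si} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

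\bibitem{SS} B.~Simon, T.~Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. \textbf{125} (1989), 113--125.

\bibitem{Sp1} H.~Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. \textbf{180} (2020), 4--22.

\bibitem{Sp2} H.~Spohn, \emph{Hydrodynamic scales of integrable many-body systems}, World Scientific, 2024; arXiv:2301.08504.

\bibitem{Th} D.~J.~Thouless, \emph{A relation between the density of states and range of localization for one dimensional random systems}, J. Phys. C \textbf{5} (1972), 77--81.

\end{thebibliography}

\end{document}
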